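# Turbulent diffusion in non-mixing Gaussian flows: a sharp criterion without weak coupling or molecular diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fannjiang and Komorowski proved that a tracer in a weak, incompressible, power-law Gaussian flow converges to Brownian motion when the Taylor–Kubo integral is finite, that is, when $\alpha+\beta<1$. We remove the weak-coupling assumption and find the exact diffusive range. At any fixed amplitude, with no molecular diffusion, the invariance principle holds if and only if $\alpha+\beta<1$ or $\alpha<0$. This follows from a necessary and sufficient spectral condition that also covers anisotropic and non-Markovian fields. We also prove the weak-coupling theorem with a rate, uniformly over all long time scales.

## 1. Introduction

### Setting

Let $d\ge2$, and let $V(t,x)$ be a centred stationary Gaussian vector field with covariance
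$$R_{jl}(t,x)=E\,V_j(t,x)V_l(0,0)=\int_{\mathbb R^d\times[0,\infty)}e^{ik\cdot x-\gamma|t|}\,\mu_{jl}(dk,d\gamma).$$
We assume the following.

* **(A1)** $\mu$ is a finite, compactly supported measure with values in the nonnegative Hermitian matrices. It satisfies $\mu(-dk,d\gamma)=\overline{\mu(dk,d\gamma)}$ and the incompressibility condition $\mu(dk,d\gamma)k=0$.
* **(A2)** For every $t$, $R(t,x)\to0$ as $|x|\to\infty$.
* **(A3)** The matrix $\Sigma=\int\gamma\,d\mu$ is invertible.

Put $m=\operatorname{tr}\mu$ and $\theta=\gamma+|k|^2$. The tracer solves
$$\dot X^x_t=\varepsilon V(t,X_t^x),\qquad X_0^x=x,$$
and we write $X_t=X_t^0$. All laws are taken over the randomness of $V$.

The *power-law fields* of [1] have $\gamma=|k|^{2\beta}$ and spectral density
$$\chi(|k|)\,|k|^{2-2\alpha-d}\big(I-k\otimes k/|k|^2\big),\qquad \alpha<1,\ \beta\ge0.$$
Here $\chi\ge0$ is continuous and compactly supported, and we take $\chi(0)>0$. These fields satisfy (A1)–(A3).

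### Previous results

**Weak coupling.** Kesten and Papanicolaou [2] proved that, for mixing fields, $X_{t/\varepsilon^2}$ converges as $\varepsilon\to0$ to a Brownian motion with the Taylor–Kubo covariance. The main theorem of [1] extends this to power-law fields with $\alpha+\beta<1$. For $\alpha+\beta>1$, a fractional Brownian motion appears on a shorter time scale [3]. Further scaling regimes are treated in [4].

**Fixed $\varepsilon$.** Without molecular diffusion, the central limit theorem is known under a spectral gap $\gamma\ge\gamma_0>0$; see [5, 6, 7] and [8, Theorem 12.13]. Chojecki [9] extended it to non-Markovian covariances of the above form, still with a gap. With molecular diffusion, invariance principles are known for a finite temporal Péclet number [10] and for flows with a stationary vector potential [6].

Komorowski and Olla [11] treat Gaussian drifts by a graded sector condition. Without molecular diffusion, such a condition requires $\gamma\gtrsim|k|^2$, which means $\beta\le1$.

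**Superdiffusion.** Bounds on the mean square displacement are proved in [12, 13]. See [15] for steady flows with molecular diffusion.

Fannjiang's non-rigorous phase diagram [14] predicts that the Brownian regime ("Regime I") is exactly $\{\alpha+\beta<1\}\cup\{\alpha<0\}$.

### New results

**Theorem 1.** Assume (A1)–(A3) and fix any $\varepsilon>0$.

**(a)** If
$$\int\frac{m(dk,d\gamma)}{\gamma+|k|^2}<\infty,\tag{1}$$
then, as $T\to\infty$, the process $(T^{-1/2}X_{Tt})_{t\ge0}$ converges in law in $C([0,\infty);\mathbb R^d)$ to a Brownian motion with a positive definite covariance matrix $\mathbf D(\varepsilon)$. All moments of $X_T/\sqrt T$ converge.

**(b)** If (1) fails, then for every $r>0$,
$$\lim_{T\to\infty}\frac1T\int_0^TP\big(|X_t|\le r\sqrt T\big)\,dt=0 .$$
In particular, the rescaled processes are not tight along any sequence $T\to\infty$.

For power-law fields, (1) reads $\int_0^1s^{1-2\alpha-2\min(\beta,1)}ds<\infty$. This gives the predicted phase boundary.

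**Corollary.** For power-law fields and any $\varepsilon>0$, the invariance principle holds if and only if $\alpha+\beta<1$ or $\alpha<0$.

To my knowledge the criterion is new. I claim no priority for part (a) in the spectral-gap case or in the graded-sector case $\gamma\gtrsim|k|^2$. Beyond those cases, (a) covers every $\beta>1$ with $\alpha<0$, including the region $\alpha+\beta\ge1$ where the Taylor–Kubo integral is infinite. It also allows the flow to have a steady component. Part (b) includes the critical lines, and it concerns the law of the displacement rather than only its second moment. It does not give a growth rate.

The second theorem contains the main theorem of [1] as the case $T=\varepsilon^{-2}$.

**Theorem 2.** Assume (A1) and $\int\gamma^{-1}dm<\infty$. Set
$$\mathbf D_{TK}=2\int\gamma^{-1}d\mu,\qquad \mathcal E(\rho)^2=\int\frac{\rho}{\gamma(\gamma+\rho)}\,dm .$$
For each $\varepsilon>0$, one can couple $X$ with a Brownian motion $\mathsf B$ of covariance $\mathbf D_{TK}$ so that
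$$\|\varepsilon^{-1}X_t-\mathsf B_t\|_p\le C_p\sqrt t\;\mathcal E(\varepsilon^2+t^{-1})\qquad(t>0,\ 2\le p<\infty),\tag{2}$$
with $C_p$ independent of $\varepsilon$ and $t$. Consequently, $X_{T\cdot}/(\varepsilon\sqrt T)$ converges in law to this Brownian motion when $\varepsilon\to0$ and $T\to\infty$ at arbitrary relative rates. If (A2) and (A3) also hold, then $|\varepsilon^{-2}\mathbf D(\varepsilon)-\mathbf D_{TK}|\le C\mathcal E(\varepsilon^2)$.

For power-law fields with $\beta>0$, one has $\mathcal E(\varepsilon^2)=O(\varepsilon^{\min\{1,(1-\alpha-\beta)/\beta\}})$, with an extra factor $|\log\varepsilon|^{1/2}$ when $\alpha+2\beta=1$.

### Method

The main tool is a commutator identity that recovers spatial derivatives from the time dependence of the flow. It takes the place of molecular diffusion. The idea comes from Hörmander's brackets and from kinetic hypocoercivity [18, 19].

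The resulting estimate is too weak to give a sector condition, but it makes the corrector sublinear in space. We then average over starting points and use volume preservation.

We also use Kipnis–Varadhan resolvents and the Lyons–Zheng forward–backward decomposition (see [8]), and the DiPerna–Lions commutator [17]. Treating $\gamma$ as an extra spectral variable follows [9]. Testing against the first Wiener chaos is standard in variational lower bounds [12, 13].

## 2. Framework

### 2.1 Operators

Let $\mathfrak h$ be the real Hilbert space of $\mathbb C^d$-valued functions with $h(-k,\gamma)=\overline{h(k,\gamma)}$, with inner product $\sum_{j,l}\int h_j\bar g_l\,d\mu_{jl}$. Let $v_j\in\mathfrak h$ be the constant function $e_j$.

Let $K_j$, $G$ and $U_x$ denote multiplication by $ik_j$, $\gamma$ and $e^{ik\cdot x}$. These operators are bounded and commute, each $K_j$ is skew, and
$$\sum_jK_jv_j=0,\qquad\langle U_xe^{-|t|G}v_j,v_l\rangle=R_{jl}(t,x).\tag{3}$$
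The vectors $U_xe^{-tG}v_j$, $t\ge0$, are total by Stone–Weierstrass. So (A2) implies that $U_x\to0$ weakly as $|x|\to\infty$.

Using an orthonormal basis $(b_n)$ of $\mathfrak h$, realize an isonormal process $\xi(h)$ on $\mathbb R^{\mathbb N}$ with the standard Gaussian measure $\pi$. Write $L^p=L^p(\pi)$, $\|\cdot\|=\|\cdot\|_2$ and $V_j=\xi(v_j)$.

Let $\mathcal P_n$ be the sum of the Wiener chaoses of order at most $n$, and let $\mathcal P=\bigcup_n\mathcal P_n$. We use these standard facts [20]:

* $\mathcal P$ is dense in $L^p$ for $p<\infty$.
* Cylindrical polynomials of degree at most $n$ are dense in $\mathcal P_n$.
* All $L^p$ norms with $p<\infty$ are equivalent on $\mathcal P_n$, also for Hilbert-valued variables.

We need the following operators.

* $a(h)$ is the derivation with $a(h)\xi(g)=\langle h,g\rangle$. Its adjoint is $a^*(h)=\xi(h)-a(h)$.
* $\tau_y$ is the measure-preserving action with $\tau_y\xi(h)=\xi(U_yh)$. Its generators are the skew derivations $\partial_j$. We put $\Delta=\sum_j\partial_j^2$.
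* $B$ is the closed $\mathfrak h$-valued derivation with $B\xi(h)=G^{1/2}h$, and $S=B^*B$. The Ornstein–Uhlenbeck semigroup $e^{-tS}$ contracts every $L^p$.

On the $n$-th chaos, $S$ and $\partial$ multiply the kernel by $\gamma_1+\dots+\gamma_n$ and $i(k^{(1)}+\dots+k^{(n)})$ respectively. They therefore commute and have norm $O(n)$ there.

Under (A2), $\tau_y\to0$ weakly on each chaos of positive order. Hence translation-invariant elements of $L^2$ are constant.

On $\mathcal P$ we have
$$[\partial_j,a^*(h)]=a^*(K_jh),\qquad[S,a^*(h)]=a^*(Gh),\qquad[V_j,a^*(h)]=\langle v_j,h\rangle,\tag{4}$$
$$a^*(G^{1/2}z)F=B^*(Fz),\qquad\|a^*(G^{1/2}z)F\|\le C\|z\|\,(\|F\|+\|BF\|).\tag{5}$$
The inequality follows from $\|a^*(h)F\|^2=\|h\|^2\|F\|^2+\|a(h)F\|^2$.

Define
$$AF=\sum_jV_j\partial_jF=\sum_j\partial_j(V_jF),\qquad L=-S+\varepsilon A,\qquad L^*=-S-\varepsilon A .$$
The two expressions for $A$ agree by (3). The operator $A$ is skew on $\mathcal P$ and bounded from $\mathcal P_n$ to $\mathcal P_{n+1}$. Again by (3),
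$$A\xi(g)=\sum_ja^*(v_j)\xi(K_jg)=\sum_ja^*(K_jg)V_j.\tag{6}$$

Put $\|f\|_*=\|S^{-1/2}f\|\in[0,\infty]$. Then $\|B^*\Psi\|_*\le\|\Psi\|$ and $\|SF\|_*=\|BF\|$.

For $\eta\in\mathbb R^d$, put $\partial^\eta=\partial+i\eta$ and $A^\eta=V\cdot\partial^\eta$. When $\eta\ne0$ we use complex scalars and Hermitian inner products.

Let $\mathcal D$ be the set of $u\in\operatorname{Dom}B$ for which some $g\in L^{3/2}$ satisfies $\langle u,L^*F\rangle=\langle g,F\rangle$ for all $F\in\mathcal P$. We then write $Lu=g$.

**Lemma 3.** For $f\in L^2$, $\lambda>0$ and $\eta\in\mathbb R^d$, there is $u\in\mathcal D$ with
$$\lambda u-Lu-i\varepsilon(\eta\cdot V)u=f,\qquad\lambda\|u\|^2+\|Bu\|^2\le\operatorname{Re}\langle f,u\rangle .$$
In particular $\|\lambda u\|\le\|f\|$. If $\eta=0$, then $\|Lu\|\le2\|f\|$, and $u$ is real when $f$ is.

*Proof.* Let $\Pi_n$ be the projection onto $\mathcal P_n$. By Lax–Milgram, the equation $\Pi_n(\lambda+S-\varepsilon A^\eta)u_n=\Pi_nf$ has a solution $u_n\in\mathcal P_n$. Since $A^\eta$ is skew,
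$$\lambda\|u_n\|^2+\|Bu_n\|^2=\operatorname{Re}\langle f,u_n\rangle.$$
Take a weak subsequential limit in the graph norm of $B$. ∎

### 2.2 Calculus along trajectories

Let $\xi_t$ be the stationary, reversible Ornstein–Uhlenbeck process
$$d\xi_t(h)=-\xi_t(Gh)\,dt+\sqrt2\,\langle G^{1/2}h,dW_t\rangle,$$
where $\xi_0$ is isonormal and $W$ is an independent cylindrical Wiener process. By (3), we may take $V_j(t,x)=\xi_t(U_xv_j)$.

Each field $\xi_t(U_xh)$ has a version that is continuous together with all its $x$-derivatives. By stationarity and Borel–Cantelli, $V$ grows at most linearly in $x$ on bounded time intervals. Thus $x\mapsto X_t^x$ is a globally defined, volume-preserving diffeomorphism.

For a Borel function $F$ on $\mathbb R^{\mathbb N}$, write $F(t,x)=F\big((\xi_t(U_xb_n))_n\big)$. Then $F(t,x+y)=(\tau_yF)(t,x)$ almost surely.

If a measurable field $\Xi\ge0$ is jointly homogeneous in space with $V$, then
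$$E\,\Xi(X_t^x)=E\,\Xi(0).\tag{7}$$
This is due to Port and Stone [16]. Indeed, with $Q_n=n+[0,1)^d$, homogeneity and volume preservation show that the left side equals
$$\sum_{n\in\mathbb Z^d}E\int_{Q_0}\Xi(X_t^x)1_{\{X_t^x\in Q_n\}}dx=\sum_{n\in\mathbb Z^d}E\int_{Q_{-n}}\Xi(X_t^x)1_{\{X_t^x\in Q_0\}}dx=E\int_{Q_0}\Xi .$$
Consequently $F(t,X_t^x)$ is stationary in $t$, with the law of $F$ under $\pi$ as its marginal. In particular, $X$ has stationary increments.

For $f\in L^1$ and $\Psi\in L^2(\pi;\mathfrak h)$, take jointly measurable versions of
$$I_t^x[f]=\int_0^tf(s,X_s^x)\,ds,\qquad M_t^x[\Psi]=\sqrt2\int_0^t\big\langle U_{X_s^x}\Psi(s,X_s^x),dW_s\big\rangle .$$
By (7) and the Burkholder–Davis–Gundy inequality,
$$\|I^x_t[f]\|_p\le t\|f\|_p\quad(p\ge1),\qquad\|M_t^x[\Psi]\|_p\le C_p\sqrt t\,\|\Psi\|_p\quad(p\ge2).\tag{8}$$

**Lemma 4.** For $u\in\mathcal D$ and each $(t,x)$, almost surely
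$$u(t,X_t^x)-u(0,x)=I_t^x[Lu]+M_t^x[Bu].\tag{9}$$

*Proof.* For cylindrical polynomials this is the Itô–Wentzell formula, and (8) extends it to $\mathcal P$. By (8), it now suffices to approximate $u$ by elements $F\in\mathcal P$ in the graph norm of $B$ so that $LF\to Lu$ in $L^1$.

Let $\varrho$ be an even, smooth, compactly supported probability density, and put $J_\delta=\int\varrho(y)\tau_{\delta y}\,dy$. The operators $\partial_jJ_\delta$ are bounded on every $L^p$. Testing the definition of $Lu$ against $J_\delta F$ gives, weakly against $\mathcal P$,
$$SJ_\delta u=s_\delta:=\varepsilon\sum_j\partial_jJ_\delta(V_ju)-J_\delta Lu\in L^{3/2}.$$

For $0<r<1$, let $O_r$ be the Mehler operator, which multiplies the $n$-th chaos by $r^n$. As $r\uparrow1$, it converges strongly to the identity on $L^p$ for $p<\infty$.

Take $F=\Pi_nO_rJ_\delta u$, and let successively $n\to\infty$, $r\uparrow1$ and $\delta\downarrow0$. All three operators commute with $S$, so $F\to u$ in the graph norm of $B$.

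Since $S$ has norm $O(n)$ on the $n$-th chaos, the first limit gives
$$LF\to-O_rs_\delta+\varepsilon V\cdot O_r\partial J_\delta u\quad\text{in }L^1.$$
The second limit turns this into $J_\delta Lu+\varepsilon c_\delta(u)$, where
$$c_\delta(u)=V\cdot\partial J_\delta u-\partial\cdot J_\delta(Vu)=\int\nabla\varrho(y)\cdot\frac{\tau_{\delta y}V-V}{\delta}\;\tau_{\delta y}u\,dy .$$
We have $\|c_\delta(u)\|_1\le C\|u\|$ uniformly in $\delta$, and $c_\delta(u)\to0$ when $u\in\mathcal P$. By density, $c_\delta(u)\to0$ in $L^1$ for every $u\in L^2$. ∎

**Lemma 5.** If $f\in\mathcal P_n$ and $2\le p<\infty$, then $\|I_t^x[f]\|_p\le C_{n,p}\sqrt t\,\|f\|_*$, with $C_{n,p}$ independent of $\varepsilon$.

*Proof.* First let $f=SF$ with $F\in\mathcal P_n$ cylindrical. Fix $t$. The reversed process $(\xi_{t-s})_{s\le t}$ has the same law as $(\xi_s)_{s\le t}$, and reversed trajectories solve the tracer equation with $-\varepsilon$ in place of $\varepsilon$.

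For $y=X_t^x$, define
$$\widehat M^y=F(0,x)-F(t,y)-I_t^x[L^*F].$$
By (9), the field $y\mapsto\widehat M^y$ has the law of $y\mapsto M_t^y[BF]$ for the coupling $-\varepsilon$. Adding the forward formula (9) gives
$$2I_t^x[SF]=M_t^x[BF]+\widehat M^{X_t^x}.\tag{10}$$
Now (7), (8) and the equivalence of norms give the claim.

If $\|f\|_*<\infty$, then $S(s+S)^{-1}f\to f$ as $s\downarrow0$, in both $\|\cdot\|$ and $\|\cdot\|_*$. Since $S$ is bounded on $\mathcal P_n$, it follows that $f$ is a limit, in both norms, of elements $SF$ with $F\in\mathcal P_n$ cylindrical. This proves the general case. ∎

## 3. Recovering spatial derivatives

In Sections 3–5 we assume (A1)–(A3), and constants may depend on $\varepsilon$. Put
$$z_j=\sum_l(\Sigma^{-1})_{jl}G^{1/2}v_l,\qquad w_j=G^{1/2}z_j .$$
Then $\langle v_l,w_j\rangle=\delta_{lj}$.

**Lemma 6.** For $H\in\mathcal P^d$ and $\eta\in\mathbb R^d$, set
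$$\phi_H=\sum_ja^*(w_j)H_j,\qquad\Theta_H=\sum_{j,l}V_lH_j\,K_lz_j+\sum_j(A^\eta H_j)\,z_j .$$
Then
$$\partial^\eta\cdot H=A^\eta\phi_H-B^*\Theta_H.\tag{11}$$

*Proof.* By (4),
$$\begin{aligned}A^\eta\phi_H&=\sum_{j,l}V_l\big(a^*(K_lw_j)H_j+a^*(w_j)\partial_l^\eta H_j\big)\\&=\sum_{j,l}\big(a^*(K_lw_j)(V_lH_j)+a^*(w_j)(V_l\partial^\eta_lH_j)\big)\\&\qquad+\sum_{j,l}\langle v_l,K_lw_j\rangle H_j+\sum_{j,l}\langle v_l,w_j\rangle\partial^\eta_lH_j .\end{aligned}$$
The first sum is $B^*\Theta_H$ by (5). The second vanishes by (3). The third is $\partial^\eta\cdot H$. ∎

For $u\in\mathcal D$ with $Lu\in L^2$, put $N(u)=\|Bu\|+\|Lu\|$. Since $\varepsilon A=-L^*-S$, identity (11) with $\eta=0$ gives
$$\varepsilon\langle u,\partial\cdot H\rangle=-\langle Lu,\phi_H\rangle-\langle Bu,B\phi_H+\varepsilon\Theta_H\rangle.\tag{12}$$

**Proposition 7.** For such $u$ and all $y\in\mathbb R^d$,
$$\|\tau_yu-u\|_{4/3}\le C(1+|y|)\,N(u).$$

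*Proof.* Let $F\in\mathcal P$ and $q=(1-\Delta)^{-1}F\in\mathcal P$. The Bessel kernel is a probability density, so $\|q\|_4\le\|F\|_4$.

Apply the interior Calderón–Zygmund estimate
$$\|q\|_{W^{2,4}(|x|<1)}\le C\big(\|\Delta q\|_{L^4(|x|<2)}+\|q\|_{L^4(|x|<2)}\big)$$
to the stationary field $q(0,\cdot)$, and take fourth moments. This gives $\|\partial q\|_4+\|\partial^2q\|_4\le C\|F\|_4$. Hence
$$\widetilde H=y\int_0^1\tau_{sy}q\,ds-\partial(\tau_yq-q)$$
satisfies
$$\partial\cdot\widetilde H=\tau_yF-F,\qquad\|\widetilde H\|_4+\|\partial\widetilde H\|_4\le C(1+|y|)\|F\|_4 .$$

Take $H=e^{-S}\widetilde H$. By Hölder's inequality and the $L^4$-contractivity of $e^{-S}$,
$$\|\Theta_H\|\le C(\|\widetilde H\|_4+\|\partial\widetilde H\|_4).$$
By (4) and (5),
$$\|\phi_H\|+\|S\phi_H\|\le C\|(1+S)^{3/2}H\|\le C\|\widetilde H\|.$$
This also bounds $\|B\phi_H\|$. Therefore (12) yields
$$|\langle(\tau_{-y}-1)e^{-S}u,F\rangle|=|\langle u,\partial\cdot H\rangle|\le C(1+|y|)N(u)\|F\|_4 .$$
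Conclude by duality, using $\|u-e^{-S}u\|\le\|S^{1/2}u\|=\|Bu\|$. ∎

**Lemma 8.** For $f\in L^1$, $t^{-1}I_t^0[f]\to Ef$ in $L^1$ as $t\to\infty$.

*Proof.* By (8), we may assume $f\in L^2$. Let $u_\lambda$ be given by Lemma 3 with $\eta=0$. Then $N(\lambda u_\lambda)\le(\sqrt\lambda+2\lambda)\|f\|$.

By Proposition 7, every weak limit point of $\lambda u_\lambda$ as $\lambda\to0$ is translation invariant, hence constant. Testing the equation against $1$ shows that the constant is $Ef$.

Thus $f-Ef$ lies in the weak closure, and so in the norm closure, of the subspace $L\mathcal D\cap L^2$. For $g$ in this subspace, (9) gives $\|I_t^0[g]\|=O(1+\sqrt t)$. Now use (8). ∎

## 4. Proof of Theorem 1(a)

Fix a component $l$. Note that $X_{t,l}=\varepsilon I_t^0[V_l]$.

### Step 1: Moments and tightness

By (1), the vectors $z=\gamma^{1/2}\theta^{-1}v_l$ and $h_j=-ik_j\theta^{-1}v_l$ belong to $\mathfrak h$. They satisfy $v_l=G^{1/2}z+\sum_jK_jh_j$. With $H_j=\xi(h_j)$, this reads
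$$V_l=B^*z+\partial\cdot H.\tag{13}$$
Put $\varphi=\phi_H/\varepsilon\in\mathcal P_2$. Then (11) gives
$$V_l=L\varphi+f,\qquad f=B^*(z+B\varphi-\Theta_H)\in\mathcal P_3,\qquad\|f\|_*<\infty.\tag{14}$$
Lemmas 4 and 5 give $\|X_t\|_p\le C_p(1+\sqrt t)$. Using (8) for $t\le1$, we obtain
$$\|X_t\|_p\le C_p\sqrt t\qquad(t>0,\ 2\le p<\infty).\tag{15}$$
Since $X$ has stationary increments, Kolmogorov's criterion gives tightness of the rescaled processes. The bound also gives uniform integrability of all powers of $|X_T|/\sqrt T$.

### Step 2: A sublinear corrector

Let $\lambda u_\lambda-Lu_\lambda=V_l$ as in Lemma 3. By (12) and (13),
$$\lambda\|u_\lambda\|^2+\|Bu_\lambda\|^2\le\langle V_l,u_\lambda\rangle\le CN(u_\lambda)\le C(1+\|Bu_\lambda\|).$$
So $Bu_\lambda$ is bounded, and $Lu_\lambda\to-V_l$ in $L^2$ as $\lambda\to0$. By weak compactness and Mazur's lemma, there are convex combinations $u^{(n)}\in\mathcal D$ and some $\Psi_l\in L^2(\pi;\mathfrak h)$ with
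$$Bu^{(n)}\to\Psi_l,\qquad Lu^{(n)}\to-V_l\qquad\text{strongly in }L^2 .$$
By Lemma 4,
$$Y_t^x:=I_t^x[V_l]-M_t^x[\Psi_l]=\lim_n\big(u^{(n)}(0,x)-u^{(n)}(t,X_t^x)\big)\quad\text{in }L^2.\tag{16}$$
By (8) and (15), $\|Y_t^x\|\le C\sqrt t$.

Put
$$\sigma(r)=\limsup_n\sup_{|y|\le r}\|\tau_yu^{(n)}-u^{(n)}\|_1.$$
For every $n_0$, Proposition 7 gives
$$\sigma(r)\le2\|u^{(n_0)}\|+C(1+r)\limsup_nN(u^{(n)}-u^{(n_0)}).$$
The last $\limsup$ tends to $0$ as $n_0\to\infty$. Hence $\sigma(r)=o(r)$ as $r\to\infty$.

Steps 3 and 4 will show that $E|Y_t^0|=o(\sqrt t)$. Fix $\Lambda\ge1$, and let $Q$ be the ball of radius $r=\Lambda\sqrt t$ centred at $0$. Write $\operatorname{av}$ for the average over $Q$. Constants below do not depend on $\Lambda$ or $t$.

### Step 3: The error is nearly independent of the starting point

For $x\in Q$, (15) gives $P(X_t^x\notin2Q)\le C\Lambda^{-2}$. By Cauchy–Schwarz, pairs $(x,x')$ for which $X_t^x$ or $X_t^{x'}$ lies outside $2Q$ contribute at most $C\sqrt t/\Lambda$ to $E\operatorname{av}_{x,x'}|Y_t^x-Y_t^{x'}|$.

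For the remaining pairs, use (16). The terms at time $0$ contribute at most $\sigma(2r)$. In the terms at time $t$, make the volume-preserving substitution $(x,x')\mapsto(X_t^x,X_t^{x'})\in(2Q)^2$. They contribute at most $4^d\sigma(4r)$. Therefore
$$\limsup_{t\to\infty}t^{-1/2}E\operatorname{av}_{x,x'}|Y_t^x-Y_t^{x'}|\le C/\Lambda.\tag{17}$$

### Step 4: The spatial average of the error is small

We first claim that, for every $\Psi\in L^2(\pi;\mathfrak h)$ and either sign of $\varepsilon$,
$$\|\operatorname{av}_xM_t^x[\Psi]\|=o(\sqrt t).\tag{18}$$
By linearity, density and (8), it suffices to take $\Psi=Fh$ with $F$ bounded and $h\in\mathfrak h$. Put $c(y)=\langle U_yh,h\rangle$, which tends to $0$ at infinity. Itô's isometry gives
$$|E\,M_t^x[\Psi]M_t^{x'}[\Psi]|\le2\|F\|_\infty^2\int_0^tE|c(X_s^x-X_s^{x'})|\,ds .$$
By volume preservation, for every $b>0$,
$$\operatorname{av}_{x'}|c(X_s^x-X_s^{x'})|\le\sup_{|y|>b}|c(y)|+\|h\|^2(b/r)^d .$$
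Letting $t\to\infty$ and then $b\to\infty$ proves (18).

We next claim that the function $f$ in (14) satisfies
$$\limsup_{t\to\infty}t^{-1/2}E\big|\operatorname{av}_xI_t^x[f]\big|\le C\Lambda^{-1/2}\|f\|_*.\tag{19}$$
By Lemma 5 and the approximation in its proof, it suffices to prove this for $f=SF$ with $F$ cylindrical. Let $Q'=\{X_t^x:x\in Q\}$. By (10),
$$2\operatorname{av}_xI_t^x[SF]=\operatorname{av}_xM_t^x[BF]+\operatorname{av}_y\widehat M^y+\frac1{|Q|}\int(1_{Q'}-1_Q)(y)\,\widehat M^y\,dy .$$
The first two terms are $o(\sqrt t)$ in $L^2$ by (18).

For the third, volume preservation, homogeneity and (15) give
$$E|Q'\triangle Q|=2\int_QP(x+X_t\notin Q)\,dx\le C|Q|\,\frac{E|X_t|}{r}\le\frac{C|Q|}{\Lambda} .$$
By (7) and (8), $E\int_{Q\cup Q'}|\widehat M^y|^2dy\le C|Q|\,t\,\|BF\|^2$. Cauchy–Schwarz now bounds the $L^1$ norm of the third term by $C\Lambda^{-1/2}\sqrt t\,\|BF\|$. This proves (19).

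Finally, (9) and (14) give
$$Y_t^x=\varphi(t,X_t^x)-\varphi(0,x)-M_t^x[B\varphi+\Psi_l]+I_t^x[f].$$
The two $\varphi$ terms are bounded in $L^2$. So (18) and (19) give
$$\limsup_{t\to\infty}t^{-1/2}E|\operatorname{av}_xY_t^x|\le C\Lambda^{-1/2}.\tag{20}$$

### Step 5: The limit

By homogeneity,
$$E|Y_t^0|=E\operatorname{av}_x|Y_t^x|\le E\operatorname{av}_{x,x'}|Y_t^x-Y_t^{x'}|+E|\operatorname{av}_xY_t^x| .$$
Apply (17) and (20), and let $\Lambda\to\infty$. This gives
$$E\big|X_{t,l}-\varepsilon M_t^0[\Psi_l]\big|=o(\sqrt t).$$

The continuous martingales $M^0[\Psi_j]$ and $M^0[\Psi_l]$ have covariation $2I_t^0[\langle\Psi_j,\Psi_l\rangle_{\mathfrak h}]$. Lemma 8 and the martingale central limit theorem [21, Theorem 7.1.4] therefore give convergence of the finite-dimensional distributions of $T^{-1/2}X_{T\cdot}$. The limit is a Brownian motion with covariance
$$\mathbf D_{jl}(\varepsilon)=2\varepsilon^2E\langle\Psi_j,\Psi_l\rangle_{\mathfrak h}.$$
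Step 1 upgrades this to functional convergence and convergence of moments.

### Step 6: Nondegeneracy

Let $c\in\mathbb R^d\setminus\{0\}$, $v=\sum_lc_lv_l$ and $F=\xi(Gv)$. By (5) and (6), $-L^*F=B^*Z$, where
$$Z=BF+\varepsilon\sum_jV_j\,K_jG^{1/2}v.$$
Hence $\langle V_l,F\rangle=-\lim_n\langle Lu^{(n)},F\rangle=\langle\Psi_l,Z\rangle$ for each $l$. Summing gives
$$\Big\langle\sum_lc_l\Psi_l,Z\Big\rangle=c\cdot\Sigma c>0.$$
So $\sum_lc_l\Psi_l\neq0$, which means $c\cdot\mathbf D(\varepsilon)c>0$. ∎

## 5. Proof of Theorem 1(b)

### Step 1: A divergent integral

For $s>0$, put
$$\Phi(s)=s+\int\min(1,s/\theta)\,dm .$$
Then $\Phi$ is increasing and $\Phi(s)/s$ is nonincreasing. Since (1) fails, $\Phi(s)/s\to\infty$ as $s\downarrow0$. Also $m\{\theta=0\}=0$, because $U_x\to0$ weakly.

The monotonicity properties give $\Phi(\theta)\le\Phi(s)\max(1,\theta/s)$. So for $0<s<s_0$,
$$\int_{\{\theta\le s_0\}}\frac{dm}{\Phi(\theta)}\ge\frac1{\Phi(s)}\int_{\{\theta\le s_0\}}\min(1,s/\theta)\,dm\ge1-\frac{s\,(1+|m|/s_0)}{\Phi(s)},$$
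where $|m|$ is the total mass of $m$. Letting $s\downarrow0$ shows that the left side is at least $1$ for every $s_0>0$. Hence $\int dm/\Phi(\theta)=\infty$, and we can fix $l$ such that
$$J(s):=\int_{\{\theta>s\}}\frac{d\mu_{ll}}{\Phi(\theta)}\longrightarrow\infty\qquad(s\downarrow0).$$

### Step 2: The characteristic function

Let $0<\lambda\le1$ and $|\eta|\le1$. Take $u$ from Lemma 3 with the constant right side $f=\lambda$. Then $\|u\|\le1$ and $\|Bu\|\le\sqrt\lambda$.

By Lemma 4 and the product rule,
$$e^{-\lambda t+i\eta\cdot X_t}u(t,X_t)+\lambda\int_0^te^{-\lambda s+i\eta\cdot X_s}ds$$
is a martingale. Taking expectations and letting $t\to\infty$ gives
$$Eu=\lambda\int_0^\infty e^{-\lambda t}\,Ee^{i\eta\cdot X_t}\,dt.\tag{21}$$

Testing the equation for $u$ against $F\in\mathcal P$ gives
$$\varepsilon|\langle u,A^\eta F\rangle|\le2\lambda\|F\|+\sqrt\lambda\,\|BF\|.\tag{22}$$
For $H\in\mathcal P_2^d$, the norms of $\phi_H$, $B\phi_H$ and $\Theta_H$ are at most $C\|H\|$. So (11) and (22) give $|\langle u,\partial^\eta\cdot H\rangle|\le C\sqrt\lambda\,\|H\|$.

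Consider the nonnegative operator $T_\eta=S-\partial^\eta\cdot\partial^\eta$ on $\mathcal P_2$. Taking $H=\partial^\eta F$, we get
$$|\langle u,T_\eta F\rangle|\le C\sqrt\lambda\,\|T_\eta^{1/2}F\|\qquad(F\in\mathcal P_2).$$
Choose $F=(\delta+T_\eta)^{-1}f_2$ and let $\delta\downarrow0$. This yields
$$|\langle u,f_2\rangle|\le C\sqrt\lambda\,\|T_\eta^{-1/2}f_2\|\qquad(f_2\in\mathcal P_2).\tag{23}$$

### Step 3: A test function

Let $g=1_{\{\theta>s\}}\Phi(\theta)^{-1}v_l$ and $F=\xi(g)$. Then $\langle v_l,g\rangle=J(s)$ and $\|BF\|^2\le J(s)$.

Fix a real $b\ne0$ and take $\eta=b\sqrt\lambda\,e_l$, with $\lambda$ so small that $|\eta|^2\le\min(s,1)$. By (3),
$$A^\eta F=ib\sqrt\lambda\,J(s)+f_2,$$
where $f_2$ is the element of the second chaos with kernel $\sum_jv_j\otimes(K_j+i\eta_j)g$. Writing $\tilde k=k+\eta$, the isometry for the second chaos gives
$$\|T_\eta^{-1/2}f_2\|^2\le2\int_{\{\theta>s\}}\left[\int\frac{\tilde k\cdot\mu(dk',d\gamma')\tilde k}{\gamma+\gamma'+|\tilde k+k'|^2}\right]\frac{\mu_{ll}(dk,d\gamma)}{\Phi(\theta)^2}.$$

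We estimate the bracket, with $\theta'=\gamma'+|k'|^2$. By incompressibility, the numerator is unchanged if $\tilde k$ is replaced by $\tilde k+k'$. It is therefore at most
$$\min\big(|\tilde k|^2,|\tilde k+k'|^2\big)\,m(dk',d\gamma').$$
If $\theta'\ge8|\tilde k|^2$, the denominator is at least $\theta'/2-|\tilde k|^2\ge3\theta'/8$. So in all cases the quotient is at most $8\min(1,|\tilde k|^2/\theta')\,m(dk',d\gamma')$.

Since $|\tilde k|^2\le4\theta$ on $\{\theta>s\}$, the bracket is at most $32\Phi(\theta)$. Thus $\|T_\eta^{-1/2}f_2\|^2\le64J(s)$.

Combining this with (22) and (23) gives
$$|b|\,J(s)\,|Eu|\le C\big(\sqrt\lambda\,\|g\|+\sqrt{J(s)}\big),$$
with $C$ independent of $s$ and $\lambda$. Let $\lambda\to0$ and then $s\to0$. By (21), for every $b\ne0$,
$$\lambda\int_0^\infty e^{-\lambda t}\,Ee^{ib\sqrt\lambda X_{t,l}}\,dt\longrightarrow0\qquad(\lambda\to0).$$
Integrating in $b$ against the standard normal law gives
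$$\lambda\int_0^\infty e^{-\lambda t}Ee^{-\lambda X_{t,l}^2/2}\,dt\to0.$$
For $\lambda=1/T$, this quantity is at least $e^{-1-r^2/2}\,T^{-1}\int_0^TP(|X_t|\le r\sqrt T)\,dt$. ∎

## 6. Proof of Theorem 2

Lemmas 4 and 5 use only (A1). In this section, constants do not depend on $\varepsilon$.

By assumption, $\zeta_j=G^{-1/2}v_j\in\mathfrak h$. Put $\mathsf B_{t,j}=M_t^0[\zeta_j]$. Since $U_x$ is orthogonal, the covariations are $2t\langle\zeta_j,\zeta_l\rangle=t(\mathbf D_{TK})_{jl}$. By Lévy's theorem, $\mathsf B$ is a Brownian motion with covariance $\mathbf D_{TK}$.

Fix $t$ and $l$. Let $\rho=\varepsilon^2+1/t$, $g=(\rho+G)^{-1}v_l$ and $F=\xi(g)$. Then
$$V_l=-LF+\varepsilon AF+\rho F,\qquad\zeta_l-BF=\rho G^{-1/2}g.$$
By (9),
$$\varepsilon^{-1}X_{t,l}-\mathsf B_{t,l}=F(0,0)-F(t,X_t)-M_t^0[\rho G^{-1/2}g]+I_t^0[\varepsilon AF+\rho F].$$

The definition of $\mathcal E$ gives
$$\sqrt\rho\,\|g\|\le\mathcal E(\rho),\qquad\|\rho F\|_*=\|\rho G^{-1/2}g\|\le\mathcal E(\rho).$$
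By (5) and (6), $AF=B^*\big(\sum_j\xi(K_jg)\zeta_j\big)$. Hence $\varepsilon\|AF\|_*\le C\varepsilon\|g\|\le C\mathcal E(\rho)$. Also $\|F\|_p\le C_p\|g\|\le C_p\sqrt t\,\mathcal E(\rho)$. Now (7), (8) and Lemma 5 give (2).

The function $\mathcal E$ is bounded and continuous, and it tends to $0$ as $\rho\downarrow0$. So (2) gives $\|X_t/\varepsilon\|_4\le C\sqrt t$ uniformly in $\varepsilon$, and hence tightness. It also gives convergence of the finite-dimensional distributions. Finally, under (A2) and (A3), let $t\to\infty$ in (2) and use Theorem 1(a) to obtain the bound on $\varepsilon^{-2}\mathbf D(\varepsilon)-\mathbf D_{TK}$. ∎
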